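\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,enumerate}
\allowdisplaybreaks

\let\pa\partial
\let\eps\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ub}{\bar u}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title[Breakdown of the hydrodynamic limit]{Breakdown of the hydrodynamic limit from smooth data for detailed balanced multi-species particle systems}
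\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that a reversible diffusive particle system need not have a deterministic macroscopic limit, even for smooth initial data. We construct a one-dimensional nearest-neighbour multi-species exclusion process with fixed rates, in detailed balance with a product measure, and an open set of smooth initial profiles for which the empirical density at a later time stays random as the lattice is refined. In particular, chaos is not propagated. The proof combines a local entropy estimate, valid on all large scales, with a stable self-similar singularity of the associated cross-diffusion system. This singularity has two stable continuations, and a fluctuation of boundedly many particles can select either of them.
\end{abstract}

\maketitle

\section{Introduction}

We study cross-diffusion systems for the densities $u=(u_1,\dots,u_n)\in[0,1]^n$ of $n$ species on the torus $\T=\R/\Z$, of the form
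\begin{equation}\label{eq:pde}
 \pa_t u=\pa_x\big(A(u)\,\pa_x u\big),\qquad A(u)=\mathsf M(u)\,G(u).
\end{equation}
Here the mobility $\mathsf M(u)$ is symmetric and positive definite in the open cube, and
\begin{equation}\label{eq:entropy}
 G(u)=h''(u),\qquad h(u)=\sum_{i=1}^n\big[u_i\log u_i+(1-u_i)\log(1-u_i)\big].
\end{equation}
Thus $\int h(u)\dd x$ is an entropy, and \eqref{eq:pde} is formally its gradient flow.

Daus, Desvillettes and Dietert \cite{DDD} traced the entropy structure of the Shigesada--Kawasaki--Teramoto (SKT) system \cite{SKT,CDJ} back to a reversible lattice model in which pairs of particles jump together. Their passage from particles to densities is formal and assumes chaos in the sense of Kac \cite{Kac}. They proposed to carry the programme over to non-quadratic models and to models with exclusion. The question behind this programme is whether detailed balance is enough to produce a deterministic macroscopic evolution.

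We show that it is not. Theorem~\ref{thm:main} in Section~\ref{sec:main} gives a reversible exclusion process with simultaneous jumps, an open set of smooth initial profiles and a time $t_1$ with the following property. For each of two separated macroscopic outcomes at time $t_1$, the probability stays bounded below as the number of sites tends to infinity. The rates and the maximal occupation of a site are fixed in this limit, and the initial configuration may be deterministic.

The mechanism has three stages. The density first follows a stable self-similar solution of \eqref{eq:pde}, which carries an oscillation of fixed size down to the lattice scale in finite time. There, a rearrangement of boundedly many particles has a probability which does not depend on the size of the system. Depending on this rearrangement, one of two stable expanding solutions then grows back to the macroscopic scale.

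For one conserved quantity, the law of large numbers holds for all times in large classes of reversible models \cite{GPV,Var,KL}. For several species we mention Quastel's theorem on colour diffusion \cite{Qua}, the general form of Varadhan's decomposition obtained by Bannai and Sasada \cite{BS}, and the derivations of SKT systems in \cite{CDHJ,BMM}. The entropy method \cite{GPV} needs uniqueness of weak solutions, and the relative entropy method \cite{Yau} needs a smooth solution. Such solutions sometimes exist globally, as was recently shown for the two-species competitive SKT system \cite{BGZ}. Our result shows that for general systems the law of large numbers itself fails without such an input.

On the PDE side, singularities of uniformly parabolic systems were constructed by Star\'a and John \cite{SJ} in dimensions at least three and by Mooney \cite{Moo1,Moo2} in dimension two. We take from \cite{Moo1,Moo2} the spiralling ansatz and the idea of making coefficients autonomous by adding components. Non-uniqueness for degenerate cross-diffusion systems with drifts was found in \cite{CJSY,EP}, and several stable expanding solutions with the same singular datum occur for the harmonic map flow \cite{GGM}. These works do not concern particle systems. For our purpose the singularity must also be stable, and we achieve this by building a feedback control into the mobility.

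The survival of microscopic noise after a singularity is known in turbulence as spontaneous stochasticity; see \cite{BMEG} for the role of thermal noise. The closest rigorous scheme that we know is that of Drivas, Mailybaev and Raibekas \cite{DMR} for singular ordinary differential equations, where a random regularisation connects a focusing attractor to a defocusing one. That an attractor is reached with positive probability under decreasing noise is a principle of stochastic approximation \cite{Ben}. Our local entropy estimate adapts an idea of Fritz \cite{Fri}. To our knowledge, a failure of the diffusive hydrodynamic limit from smooth data was not known for any ergodic reversible lattice gas with product invariant measures.

\section{Reversible particle model}\label{sec:model}

The lattice is $\Z/M\Z$, and each site holds at most $N$ particles of each species. A configuration is $\eta=(\eta_k)_k$ with $\eta_k\in\{0,\dots,N\}^n$. We write $(a)_j=a(a-1)\cdots(a-j+1)$.

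\begin{definition}[Particle model]\label{def:model}
A \emph{family of rates} $c$ consists of a finite symmetric set $\mathcal A\subset\Z^n\setminus\{0\}$ containing the unit vectors $e_i$, and of smooth functions $c_\alpha=c_{-\alpha}\ge0$ on $[0,1]^n$, $\alpha\in\mathcal A$, with $c_{e_i}>0$. On each bond $\{k,k+1\}$, the pair $(\eta_k,\eta_{k+1})=(a,b)$ jumps to $(a-\alpha,b+\alpha)$ with rate
\[
 r_\alpha(a,b)=N\,c_\alpha\Big(\frac{a+b}{2N}\Big)\,q_\alpha(a)\,q_{-\alpha}(b),\qquad
 q_\alpha(a)=\prod_{i=1}^n\frac{(a_i)_{\alpha_i^+}\,(N-a_i)_{\alpha_i^-}}{N^{|\alpha_i|}} .
\]
\end{definition}

Thus a group of particles crosses a bond at once and moves into vacant places. To $c$ we associate the matrices
\[
 \mathsf M_c(u)=\frac12\sum_{\alpha\in\mathcal A}c_\alpha(u)\prod_{i=1}^n\big(u_i(1-u_i)\big)^{|\alpha_i|}\,\alpha\otimes\alpha,\qquad A_c=\mathsf M_c\,G .
\]
Since $G^{-1}=\operatorname{diag}(u_i(1-u_i))$, the matrix $A_c$ is smooth on the closed cube. In this section, constants $C$ do not depend on $N$, $M$ or the scale $\ell$.

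\begin{lemma}\label{lem:rev}
The process is reversible for the product measure $\nu$ with one-site marginal $\nu_1(a)=2^{-nN}\prod_i\binom N{a_i}$. For every possible jump,
\begin{equation}\label{eq:rates}
 r_\alpha(a,b)\,\max\Big\{1,\frac{\nu_1(a)}{\nu_1(a-\alpha)},\frac{\nu_1(b)}{\nu_1(b+\alpha)}\Big\}\le CN .
\end{equation}
The current $J=N^{-1}\sum_\alpha\alpha\,r_\alpha$ satisfies $J(b,a)=-J(a,b)$ and, with $\Delta=(b-a)/N$,
\begin{equation}\label{eq:current}
 J(a,b)=-A_c\Big(\frac{a+b}{2N}\Big)\Delta+O\big(|\Delta|^2+N^{-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
The identity $\nu_1(a)q_\alpha(a)=\nu_1(a-\alpha)q_{-\alpha}(a-\alpha)$ and the bound $q_\alpha\le1$ give reversibility and \eqref{eq:rates}. Antisymmetry follows from $r_\alpha(b,a)=r_{-\alpha}(a,b)$. With $u=(a+b)/2N$, Taylor expansion gives
\[
 q_\alpha(a)q_{-\alpha}(b)=\prod_i\big(u_i(1-u_i)\big)^{|\alpha_i|}\,\big(1-\tfrac12\,\alpha\cdot G(u)\Delta\big)+O(|\Delta|^2+N^{-1}),
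\]
where the main term is a polynomial. In $J$ the terms of order zero cancel between $\alpha$ and $-\alpha$.
\end{proof}

Let $\cS$ be the set of smooth symmetric matrix fields $S$, compactly supported in $(0,1)^n$, such that $G^{-1}+S$ and the symmetric part of $I+SG$ are positive definite. These two pointwise conditions are open and convex in $S$, and they hold for $S=0$. The next lemma uses a classical decomposition, cf.\ \cite{MW}.

\begin{lemma}\label{lem:real}
For every $S\in\cS$ there is a family of rates with $A_c=I+SG$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty((0,1)^n;[0,1])$ equal to $1$ on the support of $S$. Take $\kappa\in(0,1)$ such that $\mathsf M'=(1-\kappa)G^{-1}+S$ is positive definite. Then
\[
 G^{-1}+S=\big(1-(1-\kappa)\chi\big)G^{-1}+\chi\mathsf M' .
\]
The first term is produced by positive rates $c_{\pm e_i}$. The convex cone generated by the $\alpha\otimes\alpha$, $\alpha\in\Z^n$, is dense in the positive semidefinite matrices. So each positive definite matrix is interior to a simplex with vertices in this cone. Barycentric coordinates and a partition of unity write $\chi\mathsf M'$ as a finite combination of the $\alpha\otimes\alpha$ with nonnegative coefficients in $C_c^\infty((0,1)^n)$. These define the remaining rates.
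\end{proof}

We shall compare the particle system with \eqref{eq:pde} on all scales, so we work on the line. For bounded functions $u,u':\R\to\R^n$ let
\[
 d(u,u')=\int_\R e^{-|x|}\Big|\int_0^x(u-u')\Big|\dd x .
\]
On the set $\cU$ of measurable functions $\R\to[0,1]^n$, this metrises weak-$*$ convergence, and $\cU$ is compact. Translations, dilations and the heat semigroup act jointly continuously on $\cU$. We also set $X=L^2(\R,e^{-|x|}\dd x;\R^n)$.

\begin{definition}[Weak and approximate solutions]
A \emph{weak solution} on a compact interval $I$ is a function $w\in C(I;\cU)$ with $w_x\in L^2(I\times(-R,R))$ for all $R$, which solves \eqref{eq:pde} in distributions. A path $u:I\to\cU$ is a \emph{$\delta$-solution} if some weak solution $w$ satisfies
\begin{equation}\label{eq:dist}
 \sup_{t\in I}d(u(t),w(t))+\|u-w\|_{L^2(I;X)}<\delta .
\end{equation}
\end{definition}

A \emph{frame} $g=(t_0,x_0,\ell)$ is the map $g(t,x)=(t_0+\ell^2t,x_0+\ell x)$. Composition with a frame preserves \eqref{eq:pde}. The microscopic field and the empirical density are
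\[
 U(t,x)=N^{-1}\eta_{\lfloor x\rfloor}(t),\qquad u^M=U\circ(0,0,M).
\]

\begin{proposition}\label{prop:local}
Fix a family of rates $c$, a compact interval $I$ and $\delta>0$. There is $N_0$ such that the following holds for $N\ge N_0$, all $M$ and all initial configurations. If $g=(t_0,x_0,\ell)$ maps $I$ to nonnegative times and $N^2\le\ell\le M$, then
\[
 \PP\big(U\circ g\text{ is not a $\delta$-solution on $I$ for }A=A_c\big)\le 1/\ell .
\]
\end{proposition}

The important feature is that, for fixed $N$, this bound is summable over geometric sequences of scales, uniformly in $M$.

By the Markov property and translation invariance, we may assume $I=[0,\tau]$, $t_0=0$ and $0\le x_0<1$. The proof is by compactness as $N\to\infty$, and a shift by $x_0/\ell\to0$ does not affect the limits, so we take $x_0=0$. For the rest of this section, time is accelerated by $\ell^2$. The letter $\QQ$ denotes the law of the process on $[0,\tau]$ conditioned on an arbitrary event of probability at least $e^{-\ell}$.

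Let $\Omega_j$ be the set of sites at distance at most $j$ from $0$. Let $f_{j,t}$ be the density, with respect to $\nu$, of the law of $\eta(t)|_{\Omega_j}$ under $\QQ$. We denote the bond $\{k,k+1\}$ by $k$, and the result of a jump across it by $\eta^{k,\alpha}$. Put
\[
 \cD_k(f)=\frac12\sum_\alpha\int r_\alpha(\eta_k,\eta_{k+1})\Big(\sqrt{f(\eta^{k,\alpha})}-\sqrt{f(\eta)}\Big)^2\dd\nu .
\]
For $k\subset\Omega_j$, convexity shows that $\cD_k(f_{j,t})$ is nondecreasing in $j$.

\begin{lemma}[Local entropy production]\label{lem:fritz}
For $R>0$ and $j=\lceil R\ell\rceil$,
\[
 \int_0^\tau\sum_{k\subset\Omega_j}\cD_k(f_{j,t})\dd t\le C_R\,\frac N\ell .
\]
\end{lemma}

\begin{proof}
Mix $\QQ$ with a small multiple of the law of the stationary process, and let this multiple tend to zero at the end. The $f_{j,t}$ are then positive and Lipschitz in $t$. Set
\[
 \omega_j=(1-e^{-1/\ell})e^{-j/\ell},\qquad \Psi_t=\frac14\sum_{j\ge0}\omega_j\log f_{j,t},
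\]
and let $\mathcal L$ be the generator before acceleration. For the unconditioned process with any initial law, the exponential of
\[
 \Psi_\tau(\eta(\tau))-\Psi_0(\eta(0))-\int_0^\tau\big(\pa_t\Psi_t+\ell^2e^{-\Psi_t}\mathcal Le^{\Psi_t}\big)(\eta(t))\dd t
\]
has mean one. By Jensen's inequality, this expression has mean at most $\ell$ under $\QQ$. Moreover $\EE_\QQ\pa_t\Psi_t=0$. Also $0\le\EE_\QQ\Psi_t\le CN\ell$, because a relative entropy on $\Omega_j$ is at most $nN(2j+1)\log2$. Hence
\begin{equation}\label{eq:jensen}
 -\int_0^\tau\EE_\QQ\big[e^{-\Psi_t}\mathcal Le^{\Psi_t}\big]\dd t\le CN/\ell .
\end{equation}

Fix $t$ and a bond $k$. There is at most one $j$ such that $\Omega_j$ contains exactly one end of $k$, and each $j$ arises from at most two bonds. Let $s_i$ be the increment of $\log f_i$ in a jump across $k$. By convexity, the increment $\nabla\Psi$ of $\Psi$ satisfies
\[
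 e^{\nabla\Psi}-1\le\frac12\sum_{i:\,k\subset\Omega_i}\omega_i\big(e^{s_i/2}-1\big)+\frac12\big(e^{\omega_js_j/2}-1\big),
\]
where the last term is absent if there is no such $j$. Multiply by the rates, sum over the jumps and take expectations. The first term gives $-\frac12\sum_i\omega_i\cD_k(f_i)$.

For the last term, pair each jump of a configuration on $\Omega_{j+1}$ with its reverse, and orient the pair so that $s=s_j\ge0$. Let $F,F'$ be the two probability fluxes, that is, the values of $\nu f_{j+1}r$. With $\omega=\omega_j$, and using $s\le e^{s/2}$, we have
\begin{align*}
 F(e^{\omega s/2}-1)+F'(e^{-\omega s/2}-1)
 &=(F-F')(1-e^{-\omega s/2})+2F\big(\cosh(\omega s/2)-1\big)\\
 &\le\omega\,|\sqrt F-\sqrt{F'}|\,\sqrt{Fe^s}+\omega^2Fe^s .
\end{align*}
Summing over the pairs gives $\sum(\sqrt F-\sqrt{F'})^2=\cD_k(f_{j+1})$. If $\mu=f_j\nu$ is the law on $\Omega_j$, then \eqref{eq:rates} gives $r_\alpha e^s\le CN\mu(\eta^{k,\alpha})/\mu(\eta)$, so that $\sum Fe^s\le CN$. By Young's inequality and the monotonicity of $\cD_k(f_i)$, the last term therefore contributes at most
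\[
 \frac14\sum_{i>j}\omega_i\cD_k(f_i)+CN\,\frac{\omega_j^2}{\sum_{i>j}\omega_i}.
\]
The fractions sum over $j$ to at most $C/\ell$. Together with \eqref{eq:jensen}, this yields
\[
 \int_0^\tau\sum_i\omega_i\sum_{k\subset\Omega_i}\cD_k(f_{i,t})\dd t\le CN/\ell .
\]
It remains to keep the terms $i\ge\lceil R\ell\rceil$ and to use monotonicity again.
\end{proof}

Write $u_k=\eta_k/N$, $\Delta_k=u_{k+1}-u_k$ and $J_k=J(\eta_k,\eta_{k+1})$. Let $\cF_k$ be generated by $\eta_k+\eta_{k+1}$ and by all the other sites. Under $\nu(\cdot|\cF_k)$, the components of $\eta_k$ are independent and hypergeometric. Hence
\begin{equation}\label{eq:moments}
 \nu(|\Delta_k|^2\,|\,\cF_k)\le C/N,\qquad \nu(|\Delta_k|^4\,|\,\cF_k)\le C/N^2 .
\end{equation}
We call a function \emph{odd at $k$} if it changes sign when $\eta_k$ and $\eta_{k+1}$ are exchanged. Such a function has conditional mean zero.

\begin{lemma}\label{lem:bond}
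Let $k\subset\Omega_j$, and let $\Phi$ be a function of $\eta|_{\Omega_j}$ with $\nu(\Phi|\cF_k)=0$. Then at time $t$, with $\mathsf D_k=\ell^2\cD_k(f_{j,t})/N$,
\[
 \ell\,|\EE_\QQ\Phi|\le C\big(N\,\EE_\QQ\,\nu(\Phi^2|\cF_k)\big)^{1/2}\,\mathsf D_k^{1/2}+C\|\Phi\|_\infty\,\mathsf D_k/N .
\]
\end{lemma}

\begin{proof}
Given $\cF_k$, the jumps $\pm e_i$ across $k$ form independent birth and death chains. The $i$th chain has the strictly monotone eigenfunction $a_i-b_i$ with eigenvalue $-2c_{e_i}$, so its spectral gap is $2c_{e_i}$. Write $\sqrt{f_{j,t}}=g_0+g_1$ with $g_0=\nu(\sqrt{f_{j,t}}|\cF_k)$. Then $\nu(g_1^2)\le C\cD_k(f_{j,t})$ and $g_0^2\le\nu(f_{j,t}|\cF_k)$. Now apply the Cauchy--Schwarz inequality to $\EE_\QQ\Phi=2\nu(\Phi g_0g_1)+\nu(\Phi g_1^2)$ and use $\ell\ge N^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Suppose that the bound fails along a sequence with $N\to\infty$. Write $u=U\circ g$ and $A=A_c$. For a given $R$, sums run over $|k|\le R\ell$, and we take $j=\lceil(R+2)\ell\rceil$. Since $M\ge\ell$, each bond is counted a bounded number of times. So Lemma~\ref{lem:fritz} gives $\ell^{-1}\int_0^\tau\sum_k\mathsf D_k\dd t\le C_R$, and the same holds for the sum over $|k|\le(R+1)\ell$.

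Let $\eps\le1/4$ and $k<k'\le k+\eps\ell+2$. We have
\[
 |u_{k'}-u_k|^2=|\Delta_k|^2+\sum_{k<i<k'}\big(|u_{i+1}-u_k|^2-|u_i-u_k|^2\big).
\]
The $i$th summand is odd at $i$ and bounded by $C|\Delta_i|$. By Lemma~\ref{lem:bond} and \eqref{eq:moments}, its mean is at most $C(1+\mathsf D_i)/\ell$. After centring $|\Delta_k|^2$, we see in the same way that its mean is at most $C/N+C(1+\mathsf D_k)/\ell$. Let $\rho_\eps$ be an even mollifier supported in $[-\eps,\eps]$. Put $u_k^\eps=(\rho_\eps*u)((k+1)/\ell)$, which is $\cF_k$-measurable. We obtain
\begin{equation}\label{eq:two}
 \EE_\QQ\int_0^\tau\frac1\ell\sum_k\big(|u_k-u_k^\eps|^2+|u_{k+1}-u_k^\eps|^2\big)\dd t\le C_R\,\eps+o(1).
\end{equation}

Next let $\Phi_k(t,\eta|_{\Omega_j})$ be odd at $k$, with $|\Phi_k|\le z_k|\Delta_k|+C(|\Delta_k|^2+1/N)$, where $z_k$ is bounded and $\cF_k$-measurable. Lemma~\ref{lem:bond} and \eqref{eq:moments} give
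\begin{equation}\label{eq:odd}
 \Big|\EE_\QQ\int_s^t\sum_k\Phi_k\Big|\le C_R\Big(\EE_\QQ\int_s^t\frac1\ell\sum_kz_k^2\Big)^{1/2}+o(1).
\end{equation}
Take $\varphi\in C_c^\infty((-R,R);\R^n)$ and $\psi\in C_c^\infty((0,\tau)\times(-R,R);\R^n)$. Let $\varphi_k$ be the mean of $\varphi$ on $[k/\ell,(k+1)/\ell]$, and let $\varphi_k'=\ell(\varphi_{k+1}-\varphi_k)$. By \eqref{eq:current}, \eqref{eq:two} and \eqref{eq:odd}, the following inequalities hold in $\QQ$-mean, with deterministic errors $o(1)$ that are uniform in $\QQ$, $s$ and $t$:
\begin{align}
 \pm\int_s^t\sum_kJ_k\cdot\varphi_k'&\le C_\varphi|t-s|^{1/2}+o(1),\label{eq:e1}\\
 \pm\int_0^\tau\sum_k\Delta_k\cdot\psi(\cdot,k/\ell)&\le C_R\|\psi\|_{L^2}+o(1),\label{eq:e2}\\
 \pm\int_0^t\sum_k\big(J_k+A(u_k^\eps)\Delta_k\big)\cdot\varphi_k'&\le C_\varphi\,\eps^{1/2}+o(1).\label{eq:e3}
\end{align}

If a functional $H$ satisfies $\EE_\QQ H\le z$ for every $\QQ$, then $\PP(H>z)<e^{-\ell}$, since otherwise we could condition on $\{H>z\}$. So each of \eqref{eq:two} and \eqref{eq:e1}--\eqref{eq:e3} holds pathwise outside an event of probability $2e^{-\ell}$. The integrand in \eqref{eq:e1} is $O(\ell)$. A union bound over $s,t\in\ell^{-2}\Z$ thus gives \eqref{eq:e1} for all $s,t$ at once, outside an event of probability $C\ell^4e^{-\ell}$. Finally, the martingale
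\[
 \int(u(t)-u(0))\cdot\varphi\dd x-\int_0^t\sum_kJ_k\cdot\varphi_k'
\]
has variance at most $C_\varphi/(N\ell)$. By Doob's inequality, it is bounded by $N^{-1/4}$ outside an event of probability $o(1/\ell)$.

Restrict $R$, $\eps$, $\varphi$, $\psi$ and the time in \eqref{eq:e3} to countable dense sets. Any finite number of the above bounds hold together with probability $1-o(1/\ell)$. By a diagonal choice we find trajectories which are not $\delta$-solutions and which eventually satisfy each of these bounds. By \eqref{eq:e1} and the martingale bound, a subsequence converges in $d$, uniformly in time, to some $w\in C(I;\cU)$. By \eqref{eq:two} it converges in $L^2(I;X)$. By \eqref{eq:e2}, $w_x\in L^2(I\times(-R,R))$ for all $R$. Since $\rho_\eps*u\to\rho_\eps*w$ locally uniformly with all space derivatives, summation by parts shows that
\[
 \int_0^t\sum_kA(u_k^\eps)\Delta_k\cdot\varphi_k'\longrightarrow\int_0^t\!\!\int A(\rho_\eps*w)\,w_x\cdot\varphi_x .
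\]
Letting $\eps\to0$ in \eqref{eq:e3}, we find that $w$ is a weak solution. This is a contradiction.
\end{proof}

\section{Breakdown of the hydrodynamic limit}\label{sec:main}

We identify functions on $\T$ with periodic functions on $\R$. The main result is the following.

\begin{theorem}\label{thm:main}
There exist $n$, a family of rates $c$ for which $z\cdot A_c(u)z\ge c_0|z|^2$ on $[0,1]^n$ with $c_0>0$, a profile $u^0\in C^\infty(\T;(0,1)^n)$, a function $\varphi\in C^\infty(\T)$, and numbers $t_1,\delta_0,N_0>0$ with the following property.

For every fixed $N\ge N_0$ there is $p_N>0$ such that, for all sufficiently large $M$ and every initial configuration with $d(u^M(0),u^0)\le\delta_0$,
\[
 \PP\Big(\int_\T u_n^M(t_1)\,\varphi\dd x\le1\Big)\ge p_N
 \qquad\text{and}\qquad
 \PP\Big(\int_\T u_n^M(t_1)\,\varphi\dd x\ge2\Big)\ge p_N .
\]
The same holds for every family of rates $c'$ with $\|A_{c'}-A_c\|_\infty\le\delta_0$, with $N_0$, $p_N$ and the threshold for $M$ depending on $c'$.
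\end{theorem}

\begin{corollary}\label{cor:main}
Let $v^0\in C^\infty(\T;(0,1)^n)$ satisfy $d(v^0,u^0)<\delta_0$. Fix $N\ge N_0$, and start from independent binomial occupation numbers with means $Nv^0(k/M)$.
\begin{enumerate}[(i)]
\item Along no sequence $M\to\infty$ does $u^M(t_1)$ converge weakly, in probability, to a deterministic profile.
\item If $\xi_1,\xi_2\in\T$ are the positions at time $t_1$ of two distinct particles of species $n$, chosen uniformly, then $\liminf_{M\to\infty}\operatorname{Cov}(\varphi(\xi_1),\varphi(\xi_2))>0$.
\item The system \eqref{eq:pde} with $A=A_c$ has at least two periodic weak solutions on $[0,t_1]$ with datum $v^0$, and no smooth one.
\end{enumerate}
\end{corollary}

The admissible data form a weakly open set, which contains trigonometric polynomials. The effect therefore does not rely on a symmetry, on roughness or on a fine tuning of the data. As long as \eqref{eq:pde} has a smooth solution, this solution is the only weak one, and $u^M$ converges to it as $N\to\infty$ with $M\ge N^2$. This follows from Proposition~\ref{prop:local} and facts (a) and (b) in Section~\ref{ss:nonlinear}.

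The rates are constructed for the purpose, and the theorem makes no claim about the SKT rates of \cite{DDD}. We do not compute $n$. The bound $p_N$ is small and is not uniform in $N$. We also do not identify the limit laws of $u^M$ for fixed $N$.

The rest of the paper proves Theorem~\ref{thm:main}. Sections~\ref{ss:profile}--\ref{ss:two} construct $S\in\cS$, and throughout $A=I+SG$. Lemma~\ref{lem:real} then provides the rates.

\subsection{A self-similar singularity}\label{ss:profile}

Let $\Lambda=e^{2\pi}$. A function $F$ on $\R^2\setminus\{0\}$ has \emph{degree} $j$ if $F(\Lambda^2t,\Lambda x)=\Lambda^jF(t,x)$. If it is continuous, it is then $O((|x|+|t|^{1/2})^j)$. Functions of degree $0$ are functions on the quotient $\Theta$ of $\R^2\setminus\{0\}$ by this dilation, which is a compact surface. Sets such as $\{t\ge0\}$ are understood without the origin.

Let $\cV$ be the space of smooth real functions of degree $1$ which solve $V_t=V_{xx}$ near $\{t\ge0\}$. For $\gamma\in1+\ii\Z$ and $t\ge0$, let $V_{\gamma,+}$ be the heat extension of $x_+^\gamma$. For $t<0$ put
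\[
 V_{\gamma,+}(t,x)=\chi\big(x/\sqrt{-t}\big)\,\EE\big[(x+\ii\sqrt{-2t}\;\Xi)^\gamma\big],
\]
where $\Xi$ is a standard Gaussian and $\chi$ is smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. Near a point $(0,x)$ with $x\neq0$, both pieces solve the heat equation and are smooth up to $t=0$, with the same trace. So they join smoothly. Let $V_{\gamma,-}(t,x)=V_{\gamma,+}(t,-x)$. The real and imaginary parts of $V_{\gamma,\pm}$ belong to $\cV$.

\begin{lemma}\label{lem:spiral}
There is $V^0\in\cV^2$ with $V^0_t\cdot V^0_{xx}>0$ on $\{t\le0\}$.
\end{lemma}

\begin{proof}
Identify $\R^2$ with $\mathbb C$ and let $\gamma=1+\ii$, so that $\gamma(\gamma-1)=\ii-1$. For $t<0$ we look for $V^0=(-t)^{\gamma/2}W(\xi)$, where $\xi=x/\sqrt{-t}$ and $W$ is even and has no zero. Put $y=\xi W'/W-\gamma$. Where $y\ne0$ and $\xi>0$,
\[
 \frac{V^0_{xx}}{V^0_t}=\frac{2W''}{yW}=\frac2{\xi^2}\,\frac{\xi y'+(y+\gamma)(y+\gamma-1)}{y}.
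\]
So we need a function $y$ without zeros such that
\begin{equation}\label{eq:ineq}
 \xi\,(\log|y|)'>-1-\operatorname{Re}\Big(y+\frac{\ii-1}y\Big).
\end{equation}
Near $\xi=0$ take $W=1-\gamma\xi^2/4$. At $\xi=0$ this gives $V^0_{xx}/V^0_t=1$ and $|y|=\sqrt2$. For large $\xi$ take the function $y_\infty$ that belongs to $V_{\gamma,+}$. It equals $2(\ii-1)\xi^{-2}+O(\xi^{-4})$, and it satisfies \eqref{eq:ineq} because $V_{\gamma,+}$ solves the heat equation there.

We now connect these two pieces. Under \eqref{eq:ineq} one can pass from any nonzero value of $y$ to any value of larger modulus, on any sufficiently short interval: take $\log y$ affine in $\log\xi$. We first pass in this way to $\frac32(\ii-1)$. On the ray $y=\rho(\ii-1)$, the right side of \eqref{eq:ineq} is $-1+\rho-1/\rho$. This is negative for $0<\rho\le\frac32$, and less than $-3$ for $\rho\le\frac13$. So we can let $\rho$ decrease to $\frac13$ and then decay like $\xi^{-3}$. Eventually $|y|<|y_\infty|$, and we pass to $y_\infty$. The corners can be rounded, because \eqref{eq:ineq} is strict and affine in $y'$.

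Integrating $\xi W'/W=y+\gamma$ gives $W$. For large $|\xi|$, the function $V^0$ is a nonzero multiple of $V_{\gamma,+}+V_{\gamma,-}$, and we extend it to $t\ge0$ by this formula. At $t=0$ we have $V^0_t=V^0_{xx}\ne0$.
\end{proof}

For vectors $r,p,q$ with $p\cdot q=1$, we shall use the symmetric matrix
\[
 [r;p,q]=r\otimes q+q\otimes r-(r\cdot p)\,q\otimes q,\qquad\text{which satisfies}\qquad [r;p,q]\,p=r .
\]
If $r$ and $p$ have degree $-1$ and $q$ has degree $1$, it has degree $0$.

\begin{lemma}\label{lem:embed}
There exist $n$, $S\in\cS$ and a smooth embedding $\ub:\Theta\to(0,1)^n$ such that:
\begin{enumerate}[(i)]
\item $\ub$ solves \eqref{eq:pde} on $\R^2\setminus\{0\}$;
\item $S$ vanishes near $\ub(\{t\ge0\})$;
\item near each point of $\{t\le0\}$, there are three indices $i$ for which the $i$th row of $S(\ub)$ vanishes and the $3\times3$ matrix $(\pa_x^k\ub_i)_{i,\,1\le k\le3}$ is invertible.
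\end{enumerate}
\end{lemma}

\begin{proof}
We first find $V^1,\dots,V^m\in\cV$ with two properties. The functions $V_x^j$ embed $\Theta$. Near each point of $\{t\le0\}$, three of the $V^j$ solve the heat equation and have $\det(\pa_x^kV^j)_{2\le k\le4}\ne0$. Note that the second property implies that $(V^j_x)_j$ is an immersion near that point.

Start with the real and imaginary parts of $V_{\gamma,\pm}$ for $\gamma=1,\,1+\ii,\,1+2\ii$. At $t=0$ the determinant condition holds, since the Wronskian of the derivatives of $|x|^{\ii},|x|^{-\ii},|x|^{2\ii}$ does not vanish. For $t>0$, the function $\pa_xV_{1,+}$ depends only on $x/\sqrt t$, with positive derivative. On $\{t\ge0\}$ it determines the orbit of a point under the dilations $(t,x)\mapsto(\lambda^2t,\lambda x)$. Along such an orbit, the pair $\pa_xV_{1+\ii,\pm}$ is multiplied by $\lambda^\ii$. This pair never vanishes, because for $t>0$ its profiles are independent solutions of one linear second-order ordinary differential equation. So we have an injective immersion on $\{t\ge0\}\subset\Theta$.

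Every function supported in a small disc in $\{t<0\}$ extends by scaling to an element of $\cV$. By compactness, finitely many cut-off heat polynomials of degrees $2,3,4$ give the determinant condition on all of $\{t\le0\}$. We now have an immersion of $\Theta$, so the pairs of distinct points with equal images form a compact set. Each such pair has a point in $\{t<0\}$, and is separated by the $x$-derivative of a bump function there. Finitely many bumps give an embedding.

Let $V=(\eps V^0,\eps^2V^1,\dots,\eps^2V^m)$ and $\ub=(\frac12,\dots,\frac12)+V_x$. Put $f=V_t-V_{xx}$ and $p=G(\ub)\ub_x$. Since $\ub_t=\pa_x(\ub_x+f)$, property (i) holds if $S(\ub)p=f$. On $\{t\le0\}$ let $a=V^0_{xx}$ and $b=V^0_t$, and define
\[
 S_0=\frac14\Big(\frac{b\otimes b}{a\cdot b}-\frac{a\otimes a}{|a|^2}\Big)\oplus0,\qquad
 q=\frac{(p_1,p_2,0,\dots,0)}{p_1^2+p_2^2},\qquad
 \bar S=S_0+[f-S_0p;\,p,q].
\]
Then $\bar Sp=f$. For $i\ge3$ the $i$th row of $\bar S$ is $f_iq$, which gives (iii). The matrix $\bar S$ vanishes near $t=0$, and we extend it by zero to $\Theta$.

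We have $G(\ub)=4I+O(\eps^2)$ and $4S_0a=b-a$. On a compact fundamental domain this gives $f-S_0p=O(\eps^2)$, $p=O(\eps)$ and $q=O(1/\eps)$. Hence $\bar S=S_0+O(\eps)$. Since $a\cdot b>0$, the matrix $I+4S_0$ is positive definite. So for small $\eps$ the two inequalities defining $\cS$ hold along $\ub$.

Let $\pi$ be the nearest-point projection onto $\ub(\Theta)$, regarded as a map to $\Theta$. Set $S(u)=\chi(u)\bar S(\pi u)$, where $0\le\chi\le1$ equals $1$ near $\ub(\Theta)$ and is supported in a thin tube around it. By openness and convexity, $S\in\cS$.
\end{proof}

\subsection{Linear stabilisation}\label{ss:linear}

For $t<0$, the linearisation of \eqref{eq:pde} at $\ub$ is
\begin{equation}\label{eq:lin}
 v_t=\pa_x\big(A(\ub)v_x+Bv\big),\qquad Bv=\big(DA(\ub)v\big)\ub_x .
\end{equation}
On compact intervals of negative times the coefficients are smooth and bounded, and $A$ is coercive. So \eqref{eq:lin} is well posed in $X$ by the energy method, and its solutions satisfy interior estimates of all orders. The equation is invariant under the frame $(0,0,\Lambda^{-1})$. Define
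\[
 \cT:X\to X,\qquad v(-1,\cdot)\mapsto v(-\Lambda^{-2},\Lambda^{-1}\cdot).
\]
This operator is compact, by interior regularity and because the dilation turns the weight into $e^{-\Lambda|x|}$. The symmetries of \eqref{eq:pde} give the solutions $\ub_t$, $\ub_x$ and $2t\ub_t+x\ub_x$, whose linear combinations we call \emph{symmetry modes}. Their values at $t=-1$ span a $\cT$-invariant subspace $\Sigma\subset X$.

We remove all other instabilities by adding species which measure the perturbation, correct it, and are then swept away.

\begin{lemma}\label{lem:stab}
There exist $n$, $S\in\cS$ and an embedding $\ub$ with properties (i) and (ii) of Lemma~\ref{lem:embed}, such that $\ub_{n-1}=\ub_n=\frac12$ and $\cT$ has spectral radius less than one on $X/\Sigma$.
\end{lemma}

\begin{proof}
Start from Lemma~\ref{lem:embed}, and let $\cT_0$ be the corresponding operator. Fix open intervals $I_1<I_2<I_3$ with disjoint closures contained in $(-1,-\Lambda^{-2})$.

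\emph{Step 1: available modifications.} We can add species, extending $\ub$ by the constant $\frac12$. We extend $S$ by zero rows and columns and cut it off in the new variables away from $\frac12$. In \eqref{eq:lin}, each new component $y$ then solves an uncoupled heat equation.

Let $E(t,x)$ be a smooth matrix field, compactly supported in $(-1,-\Lambda^{-2})\times\R$, with $E\ub_t=E\ub_x=0$. Extend it to a field of degree $-1$, and add to $S$ the term
\[
 \chi(u)\,\big[E\,(u-\ub);\,p,\,p/|p|^2\big],\qquad p=G(\ub)\ub_x\neq0,
\]
where $E$, $\ub$ and $p$ are evaluated at $\pi u$. This term vanishes on $\ub(\Theta)$ and near $\ub(\{t\ge0\})$. It is small if the cutoff $\chi$ is supported in a thin tube. So we stay in $\cS$, and (i) and (ii) persist. Since $E$ annihilates tangent vectors, the effect on \eqref{eq:lin} is to replace $B$ by $B+E$.

Let $v$ denote the old components. For each new component $y$ we can therefore add:
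\begin{itemize}
\item during $I_1$, a term $\pa_x(\psi\cdot v)$ to the equation for $y$, where $\psi\perp\ub_t,\ub_x$;
\item during $I_2$, a term $\pa_x(\Phi y)$ to the equation for $v$;
\item during $I_3$, a term $-\pa_x(by)$ to the equation for $y$.
\end{itemize}
Here $\psi$, $\Phi$ and $b$ are smooth, compactly supported and otherwise arbitrary. The new operator has the block form
\begin{equation}\label{eq:block}
 \cT=\begin{pmatrix}\cT_0+K&\cT_{12}\\ \cT_{21}&\cT_{22}\end{pmatrix}.
\end{equation}
Its first row does not depend on $b$, and $K$ and $\cT_{21}$ vanish on $\Sigma$. Because the intervals are disjoint, the contributions of different new species to $K$ add up. So the attainable operators $K$ form a vector space $\mathcal K$.

\emph{Step 2: what can be measured.} An \emph{observation} is a functional $v(-1)\mapsto\psi_0\cdot v(t_0,x_0)$ for the unmodified equation, where $(t_0,x_0)\in I_1\times\R$ and $\psi_0\perp\ub_t,\ub_x$ at that point. Let $\mathcal N$ be the common kernel of all observations. We claim that $\cT_0\mathcal N\subset\Sigma$.

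If $v(-1)\in\mathcal N$, then $v=a\ub_x+a'\ub_t$ on $I_1\times\R$, with smooth scalar functions $a,a'$. Take one of the three indices $i$ of Lemma~\ref{lem:embed}(iii). Locally along the surface, the $i$th row of $A$ equals $e_i$, so its derivative in the tangent direction $v$ is zero. Hence both $\ub_i$ and $v_i$ solve the heat equation there. This gives
\[
 (a_t-a_{xx})\,\pa_x\ub_i+(a'_t-a'_{xx}-2a_x)\,\pa_x^2\ub_i-2a'_x\,\pa_x^3\ub_i=0 .
\]
By the invertibility in (iii), we get $a'_x=0$, $a'_t=2a_x$ and $a_t=a_{xx}$ on all of $I_1\times\R$. Thus $a'=a_1+2a_3t$ and $a=a_2+a_3x$ with constants $a_j$. So $v$ is a symmetry mode from $I_1$ onwards, which proves the claim.

\emph{Step 3: what can be corrected.} Let $\mathfrak o$ be an observation at $(t_0,x_0)$, and let $\Gamma$ be the heat kernel. Let $\psi$ approximate $\psi_0\delta_{(t_0,x_0)}$ through normal fields, and take $y(-1)=0$. By interior regularity,
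\[
 y(t,x)\longrightarrow\mathfrak o(v(-1))\,\Gamma_x(t-t_0,x-x_0)
\]
uniformly on $I_2\times\R$ and uniformly for $\|v(-1)\|_X\le1$. The last factor vanishes only at $x=x_0$. So we can choose $\Phi$ with $\Phi\Gamma_x=\zeta(t)\Phi_1(x)$, where $\zeta$ approximates a Dirac mass at some $t'\in I_2$ and $\Phi_1\in C_c^\infty(\R\setminus\{x_0\})$ is an arbitrary vector field.

Let $\cT'$ be the evolution \eqref{eq:lin} from $t'$ to $-\Lambda^{-2}$, followed by the dilation. By Duhamel's formula, the norm closure $\overline{\mathcal K}$ contains the rank-one operator $(\cT'\Phi_1')\otimes\mathfrak o$. The functions $\Phi_1'$ are dense in $X$. Indeed, a function orthogonal to all of them is a constant multiple of $e^{|x|}$ on each side of $x_0$, and lies in $X$ only if it is zero. Since $\cT_0$ factors through $\cT'$, the space $\overline{\mathcal K}$ contains $z\otimes\mathfrak o$ for every $z$ in the closure of the range of $\cT_0$.

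Let $\Pi$ be the orthogonal projection onto $\mathcal N$. The observations span a dense subspace of $\mathcal N^\perp$, and $\cT_0$ is compact. Hence $-\cT_0(1-\Pi)\in\overline{\mathcal K}$. Fix $K\in\mathcal K$ with $\|\cT_0+K-\cT_0\Pi\|\le\frac12$. By Step 2, the operator $\cT_0+K$ has norm at most $\frac12$ modulo $\Sigma$. We add two further species, the last two, with $\psi=0$ and $\Phi=0$.

\emph{Step 4: sweeping.} For all new species, first take $b=k\zeta(t)\tanh x$, where $\zeta\in C_c^\infty(I_3)$ has integral one. The weight $\rho=1/\cosh x$ is equivalent to $e^{-|x|}$. It satisfies $\rho''\le\rho$ and $b\rho'-b_x\rho=-k\zeta\rho$. Hence, during $I_3$,
\[
 \frac{\mathrm d}{\mathrm dt}\int y^2\rho=-2\int y_x^2\rho+\int y^2\,(\rho''+b\rho'-b_x\rho)\le(1-k\zeta)\int y^2\rho .
\]
So the second row of \eqref{eq:block} tends to zero in norm as $k\to\infty$. The limit operator is triangular and has spectral radius at most $\frac12$ on $X/\Sigma$. By upper semicontinuity, the spectral radius is less than one for some finite $k$.

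Finally we cut off $b$ outside $[-R,R]$. The difference between the two solutions has a source $\pa_xF$ with $|F|\le C|y|\mathbf 1_{|x|\ge R}$. The energy estimate with weight $e^{-2|x|}$ and the inequality $\Lambda\ge2$ show that $\cT$ changes by $O(e^{-R/2})$ in norm. We take $R$ large.
\end{proof}

\subsection{Two continuations}\label{ss:two}

By property (ii), $\ub(t)=e^{t\pa_x^2}\ub(0)$ for $t>0$. We now create a second continuation, in which the last two species develop a pattern.

Choose a smooth curve $Z:\R\to\R^2$ with $Z'\ne0$ everywhere and $Z(\xi)=(0,V_{1,+}(1,-|\xi|))$ for $|\xi|\ge1$. For a new small parameter $\eps$ and $t>0$, define
\[
 Y=\eps Z'(x/\sqrt t),\qquad f=\eps\,(\pa_t-\pa_x^2)\big[\sqrt t\,Z(x/\sqrt t)\big].
\]
We regard them as vectors in the last two coordinates of $\R^n$, and extend them by zero to $\{t\le0\}$. They are smooth, of degrees $0$ and $-1$, and $Y_t=\pa_x(Y_x+f)$. The function $f$ is supported in $\{|x|\le\sqrt t\}$, where $|Y|\ge\eps z_0$ for some $z_0>0$. Put
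\[
 \ub^\sigma=\ub+\sigma Y,\qquad\sigma\in\{0,1\}.
\]

\begin{lemma}\label{lem:two}
For small $\eps$, one can change $S\in\cS$ by $O(\eps)$, away from $\ub(\Theta)$, so that $\ub^0$ and $\ub^1$ both solve \eqref{eq:pde} for $t>0$. For $t>0$ and $z\in[0,1]^n$ they satisfy
\begin{equation}\label{eq:flat}
 |\ub^\sigma_x|\le\frac{C_0}{|x|+\sqrt t},\qquad
 |A(z)-A(\ub^\sigma)|\le C_0\,\eps\,|z-\ub^\sigma|+C_\eps|z-\ub^\sigma|^3,
\end{equation}
with $C_0$ independent of $\eps$.
\end{lemma}

\begin{proof}
Write $u=(u',(\frac12,\frac12)+y)$ with $y\in\R^2$. The projection $\pi$ depends only on $u'$. Let $\chi(u')$ be a cutoff to a tube as before. Let $\chi_1$ be a cutoff supported in $\{|y|\le z_0/2\}$ and equal to $1$ near $0$. Add to $S$ the term
\[
 \chi(u')\,\chi_1\Big(\frac{y-Y}\eps\Big)\,\big[f;\ G(\ub^1)\ub^1_x,\ p/|p|^2\big],\qquad p=G(\ub)\ub_x,
\]
where all functions of $(t,x)$ are evaluated at $\pi u'$. The bracket is defined, because $p$ vanishes in the last two coordinates and agrees with $G(\ub^1)\ub_x^1$ in the others. The term is $O(\eps)$, so we stay in $\cS$. It vanishes for $|y|<\eps z_0/2$, hence near $\ub(\Theta)$.

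Near the compact set $\ub^1(\{t\ge0\})$, the old $S$ vanishes and both cutoffs equal $1$. So $S(\ub^1)G(\ub^1)\ub^1_x=f$, and $\ub^1$ is a solution. Moreover $|DA|\le C\eps$ near this set, while $DA=0$ near $\ub(\{t\ge0\})$. This gives the second bound in \eqref{eq:flat} for $z$ close to $\ub^\sigma$, and the cubic term covers all other $z$. The first bound holds by scaling.
\end{proof}

This change does not affect \eqref{eq:lin}. We fix $\eps$ in the proof of Lemma~\ref{lem:up}, by a condition that involves only constants independent of $\eps$. This completes the construction of $A$.

\subsection{Nonlinear stability}\label{ss:nonlinear}

Let $w$ be a weak solution, and let $\zeta(x)$ be Lipschitz with compact support. Let $v$ be a solution which is smooth near the support of $\zeta$, and put $e=w-v$. Testing the equation for $e$ with $\zeta^2e$ gives
\begin{equation}\label{eq:energy}
 \frac{\mathrm d}{\mathrm dt}\int\zeta^2|e|^2+c_0\int\zeta^2|e_x|^2\le C\int\zeta^2|A(w)-A(v)|^2|v_x|^2+C\int\zeta_x^2|e|^2 .
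\end{equation}
The constants depend only on the supremum and the coercivity of $A$. By approximation we may take $\zeta^2=e^{-|x|}$. We obtain two standard facts.
\begin{enumerate}[(a)]
\item Taking $v$ constant bounds $w_x$ in $L^2(I;X)$. By the equation and the Aubin--Lions lemma, the weak solutions on $I$ form a compact set for the distance in \eqref{eq:dist}. Likewise, if $\delta_j\to0$ and $A_j\to A$ uniformly, then any sequence of $\delta_j$-solutions for $A_j$ has a subsequence converging to a weak solution for $A$.
\item If $v$ is smooth and $v_x$ is bounded, then $\|e\|_{L^\infty(I;X)}+\|e_x\|_{L^2(I;X)}\le C\|e(\min I)\|_X$. In particular, $v$ is the only weak solution with its initial value.
\end{enumerate}

Write $\|\cdot\|_*$ for the norm of $L^2([-2,-1];X)$. Let $\ub^\sigma_\mu=\ub^\sigma\circ(0,0,\mu)$, which depends only on $\mu>0$ modulo $\Lambda^\Z$. The profiles left by the singularity form the compact set
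\[
 \cC=\{\ub(0,\mu\,\cdot):\mu>0\}\subset\cU .
\]

\begin{lemma}[Descent]\label{lem:down}
There are $\theta\in(0,\frac1{100})$ and $C_1$ with the following properties.
\begin{enumerate}[(i)]
\item For every small $\delta>0$ there are $\delta'>0$ and a finite set $\cG$ of frames within $C_1\delta$ of $(0,0,\theta)$ such that every $\delta'$-solution $u$ on $[-2,1]$ with $\|u-\ub\|_*\le\delta$ satisfies $\|u\circ g-\ub\|_*\le\delta$ for some $g\in\cG$.
\item Let $\kappa_1>0$. If $\delta$, $\delta'$ and $|t|+|x|$ are small enough in terms of $\kappa_1$, then every such $u$ satisfies $d(u(t,x+\lambda\,\cdot),\cC)\le\kappa_1$ for $\theta/2\le\lambda\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (b), a weak solution with $\|w-\ub\|_*\le2\delta$ has $\|w(-1)-\ub(-1)\|_X\le C_2\delta$. By Lemma~\ref{lem:stab} we can fix $\theta=\Lambda^{-m}$ with the following property. For every solution of \eqref{eq:lin} with $\|v(-1)\|_X\le C_2$, there is a symmetry mode $v^s=a_1\ub_t+a_2\ub_x+a_3(2t\ub_t+x\ub_x)$ with $|a_j|\le C$ and
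\[
 \|v\circ(0,0,\theta)-v^s\|_*\le\tfrac14 .
\]
We claim that, for small $\delta$, each such $w$ on $[-2,1]$ satisfies $\|w\circ g-\ub\|_*<\delta/2$ for some $g$ within $C_1\delta$ of $(0,0,\theta)$. Here $C_1$ is determined by the bound on the $a_j$.

Otherwise take counterexamples $w_j$ with $\delta_j\to0$, and let $e_j=(w_j-\ub)/\delta_j$. On $I=[-1,-\theta^2/2]$ these functions are bounded in the norms of (b). They solve
\[
 \pa_te_j=\pa_x\big(A(w_j)\pa_xe_j+B_je_j\big),\qquad
 B_jz=\int_0^1\big(DA(\ub+s(w_j-\ub))z\big)\ub_x\dd s .
\]
Along a subsequence, the coefficients converge boundedly and almost everywhere to those of \eqref{eq:lin}. By the Aubin--Lions lemma, a subsequence of $e_j$ converges in $L^2(I\times(-R,R))$, for all $R$, to a solution $v$ of \eqref{eq:lin} in the energy class with $\|v(-1)\|_X\le C_2$. Take its symmetry mode $v^s$ and put
\[
 g_j=(0,0,\theta)\circ(-\delta_ja_1,\,-\delta_ja_2,\,1-\delta_ja_3).
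\]
Since $\ub$ has degree $0$, we obtain
\[
 \frac{w_j\circ g_j-\ub}{\delta_j}=e_j\circ g_j+\frac{\ub\circ g_j-\ub}{\delta_j}\longrightarrow v\circ(0,0,\theta)-v^s
\]
in $\|\cdot\|_*$. The tails of $e_j\circ g_j$ are uniformly small because the dilation improves the weight. The limit has norm at most $\frac14$, which proves the claim.

By (a), finitely many frames suffice for a given $\delta$. Then (i) follows for $\delta'$ small compared with $\delta$.

For (ii), let $\delta,\delta',t,x\to0$ along a sequence. By (a), a subsequence of the paths converges to a weak solution which equals $\ub$ on $[-2,-1]$. By (b) and continuity in $d$, it equals $\ub$ on $[-2,0]$. So all limit points of $u(t,x+\lambda\,\cdot)$ lie in $\cC$.
\end{proof}

For a path $u$ on $[0,2]$, we measure the distance from the continuation $\sigma$ by
\[
 \mathsf d_\sigma(u)=\sup_{1\le t\le2}d\big(u(t),\ e^{t\pa_x^2}u(0)+\sigma Y(t)\big).
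\]

\begin{lemma}[Ascent]\label{lem:up}
For every small $\beta>0$ there are $L\ge2$, $s>0$ and $0<\kappa'\le\kappa\le\beta$ such that the following holds for $\sigma\in\{0,1\}$ and all $\mu>0$.
\begin{enumerate}[(i)]
\item If $u$ is a $\kappa$-solution on $[0,2L^2]$ with $d(u(0),\cC)\le\kappa$ and $\mathsf d_\sigma(u)\le\beta$, then $\mathsf d_\sigma(u\circ(0,0,L))\le\beta$.
\item If $u$ is a $\kappa'$-solution on $[0,2]$ with $d(u(0),\ub^\sigma_\mu(s))\le\kappa'$, then $\mathsf d_\sigma(u)\le\beta$.
\item $d(\ub_\mu^\sigma(s,\lambda\,\cdot),\cC)\le\kappa/4$ for all $\lambda\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $w$ be a weak solution on $[0,2L^2]$ with $w(0)=\ub(0,\mu\,\cdot)$ and $\mathsf d_\sigma(w)\le\beta$. Put $e=w-\ub^\sigma_\mu$, and let $\|\cdot\|$ be the unweighted norm of $L^2(\R)$. The bounds \eqref{eq:flat} hold for $\ub_\mu^\sigma$, and $e(0)=0$.

Use \eqref{eq:energy} with $\zeta=0$ for $|x|\le R$ and $\zeta=1$ for $|x|\ge2R$. A further cutoff at a scale $R'$ costs $O(1/R')$, since $e$ is bounded, and can be removed. We get
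\[
 \int_{|x|\ge2R}|e(t)|^2\dd x\le C/R\qquad\text{for }t\le2 .
\]
On $[1,2]$ we have $d(w,\ub_\mu^\sigma)\le\beta$. Together with the gradient bound in (a), this makes $e$ small in $L^2([1,2]\times[-2R,2R])$ for small $\beta$. So, given $\beta_1\in(0,1)$, for all small $\beta$ there is $t'\in[1,2]$ with $\|e(t')\|^2\le\beta_1$.

Now let $\zeta\to1$ in \eqref{eq:energy}, and use \eqref{eq:flat} and $\int|e|^6\le\|e\|^4\|e_x\|^2$. For $t\ge t'$ this gives
\[
 \frac{\mathrm d}{\mathrm dt}\|e\|^2+c_0\|e_x\|^2\le\frac{C\eps^2}t\|e\|^2+\frac{C_\eps'}t\|e\|^4\|e_x\|^2,
\]
with $C$ independent of $\eps$. We fix $\eps$ with $C\eps^2\le\frac14$, and then $\beta_1$ with $C_\eps'\beta_1^2<c_0$. As long as $C_\eps'\|e\|^4\le c_0t$, the last term is absorbed, and $\|e(t)\|^2\le\beta_1t^{1/4}$. This bound implies $C_\eps'\|e\|^4<c_0t$, so it holds up to $t=2L^2$. After rescaling we get $\mathsf d_\sigma(w\circ(0,0,L))\le CL^{-1/4}$. We fix $L$ so that this is at most $\beta/2$. By compactness (a), statement (i) follows for small $\kappa$.

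As $s\to0$, we have $\ub_\mu^\sigma(s)\to\ub(0,\mu\,\cdot)$ in $d$ and $\mathsf d_\sigma(\ub^\sigma_\mu(s+\cdot))\to0$, uniformly in $\mu$. Also $\ub^\sigma_\mu(s,\lambda\,\cdot)=\ub^\sigma_{\mu\lambda}(s/\lambda^2)$. Fix $s$ so that (iii) holds and $\mathsf d_\sigma(\ub^\sigma_\mu(s+\cdot))\le\beta/2$. Then (a) and (b) give (ii) for small $\kappa'$.
\end{proof}

Either continuation can be started by a local rearrangement of mass.

\begin{lemma}\label{lem:seed}
With the constants of Lemma~\ref{lem:up}, there are an integer $m$ and $\kappa_1>0$ with the following property. Let $\sigma\in\{0,1\}$, $j_*\ge m$, and let $u\in\cU$ satisfy $d(u(L^j\cdot),\cC)\le\kappa_1$ for $0\le j\le j_*$. Then there are $\mu$ and $\hat u\in\cU$ such that $\hat u-u$ is supported in $[-L^m,L^m]$ and has integral zero, and
\[
 d(\hat u,\ub_\mu^\sigma(s))\le\kappa'/2,\qquad d(\hat u(L^j\cdot),\cC)\le\kappa/2\quad\text{for }0\le j\le j_* .
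\]
\end{lemma}

\begin{proof}
Let $R=L^m$, and choose $\mu$ with $d(u(R\,\cdot),\ub(0,\mu R\,\cdot))\le\kappa_1$. Put $\hat u=\ub_\mu^\sigma(s)+z$ on $[-R,R]$ and $\hat u=u$ elsewhere, where the constant $z\in\R^n$ preserves the integral.

Consider any sequence with $m\to\infty$ and $\kappa_1\to0$. Then $\ub^\sigma_\mu(s,R\,\cdot)-u(R\,\cdot)\to0$ weakly. Hence $z\to0$, so that eventually $\hat u\in\cU$ and the first bound holds. For the second bound, let $\lambda=L^j$ vary along the sequence, and pass to a subsequence on which $\lambda/R$ converges in $[0,\infty]$. If the limit is $0$, then $d(\hat u(\lambda\,\cdot),\ub_\mu^\sigma(s,\lambda\,\cdot))\to0$, and Lemma~\ref{lem:up}(iii) applies. If it is positive and finite, then $(\hat u-u)(\lambda\,\cdot)\to0$ weakly, because this holds for $\lambda=R$. If it is infinite, the same is true because the support shrinks to a point. In the last two cases the hypothesis on $u$ gives the bound.
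\end{proof}

\subsection{Passing through the lattice scale}

We can now prove Theorem~\ref{thm:main}. By the strong Markov property, Proposition~\ref{prop:local} also applies conditionally to a frame which is determined at a stopping time, provided the corresponding time interval does not start before that stopping time.

\emph{Choice of the constants.} The function $Y_n(\frac32,\cdot)$ is not constant. Choose $\psi\in C_c^\infty(\R)$ with $\int\psi=0$ and $\int\psi\,Y_n(\frac32,\cdot)=3$. Every element of $\cC$ has last component $\frac12$. An integration by parts therefore gives the following for small $\beta$. If $\mathsf d_\sigma(u)\le\beta$ and $d(u(0),\cC)\le\beta$, then
\begin{equation}\label{eq:read}
 \Big|\int u_n(t,x)\,\psi(x+x')\dd x-3\sigma\Big|\le C\beta\le1\qquad\text{for }|t-\tfrac32|+|x'|\le\beta .
\end{equation}
Fix such a $\beta$. Take $L,s,\kappa,\kappa'$ from Lemma~\ref{lem:up}, and then $m,\kappa_1$ from Lemma~\ref{lem:seed}. Next fix $\delta$ small in terms of $\theta$, $C_1$, $\kappa_1$ and $\beta$. Take $\cG$ and $\delta'\le\min(\delta,\kappa')$ from Lemma~\ref{lem:down}. By (a) and (b) we can decrease $\delta'$ so that every $\delta'$-solution on $[-2,1]$ with $d(u(-2),\ub(-2))\le\delta'$ has $\|u-\ub\|_*\le\delta$.

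For small $\varrho\in(0,1)$, choose $u^0\in C^\infty(\T;(0,1)^n)$ equal to $\ub(-2,x/\varrho)$ for $|x|\le\frac14$. We take $\varrho$ so small that $d(u^0(\varrho\,\cdot),\ub(-2))\le\delta'/2$. Let $\varphi$ be the periodisation of $\varrho^{-1}\psi(\cdot/\varrho)$, and let $t_1=\frac72\varrho^2$.

Choose $\delta_0$ so that $d(u,u^0)\le\delta_0$ implies $d(u(\varrho\,\cdot),\ub(-2))\le\delta'$ for $u\in\cU$. By (a) we can also require that, whenever $\|A_{c'}-A\|_\infty\le\delta_0$, every $\delta_0$-solution for $A_{c'}$ on $[-2,1]$ or $[0,2L^2]$ is a $\delta'$-solution for $A$. Fix such rates $c'$, for instance $c'=c$. Let $N\ge N_0$, where $N_0$ is given by Proposition~\ref{prop:local} for $\delta_0$ and these two intervals. Finally let $\ell_0\ge N^2$ be large, and let $M$ be large in terms of $\ell_0$. Below, $C$ does not depend on $\ell_0$ or $M$.

\emph{Descent.} Put $\lambda_0=\varrho M$ and $g_0=(2\lambda_0^2,0,\lambda_0)$. With probability at least $1-1/\lambda_0$, the path $U\circ g_0$ is a $\delta'$-solution on $[-2,1]$, and then $\|U\circ g_0-\ub\|_*\le\delta$.

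We construct frames $g_k=(\tau_k,x_k,\lambda_k)$ such that $T_k=\tau_k-\lambda_k^2$ is a stopping time at which $g_k$ is known. We stop at the first index $k_*$ with $\lambda_{k_*}<2\ell_0/\theta$. Before that, consider the candidates $g_k\circ g$ with $g\in\cG$. Among those with $\|U\circ g_k\circ g-\ub\|_*\le\delta$, let $g_{k+1}$ be the one whose time window $[-2,-1]$ ends first, with ties broken in a fixed order. If there is none, the construction fails and we set $T_{k+1}=\infty$.

The windows of all candidates start after $T_k$, and their scales lie in $[\theta\lambda_k/2,2\theta\lambda_k]$. So, conditionally on the past at $T_k$, all the paths $U\circ g_k\circ g$ are $\delta'$-solutions on $[-2,1]$, except with probability at most $2|\cG|/(\theta\lambda_k)$. These bounds sum to at most $C/\ell_0$. By Lemma~\ref{lem:down}(i), with probability at least $\frac12$ the construction reaches $k_*$ and all the $U\circ g_k$ are $\delta'$-solutions.

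Write $T_*=T_{k_*}$ and $x_*=x_{k_*}$. Summing geometric series gives
\begin{equation}\label{eq:centre}
 |x_*-x_k|\le2C_1\delta\lambda_k,\qquad |T_*-\tau_k|\le2C_1\delta\lambda_k^2+\lambda_{k_*}^2 .
\end{equation}
Each $\lambda\in[\lambda_{k_*},\lambda_0]$ lies in $[\theta\lambda_k/2,\lambda_k]$ for some $k<k_*$. So Lemma~\ref{lem:down}(ii) gives a constant $C_3\ge1$, independent of $\ell_0$ and $M$, such that
\begin{equation}\label{eq:debris}
 d\big(U(T_*,x_*+\lambda\,\cdot),\cC\big)\le\kappa_1\qquad\text{for }C_3\ell_0\le\lambda\le\lambda_0 .
\end{equation}
The event that the construction reaches $k_*$ and that \eqref{eq:debris} holds is determined at time $T_*$. It has probability at least $\frac12$. We now condition on the past at $T_*$, within this event.

\emph{Fluctuation.} Fix $\sigma\in\{0,1\}$. Choose the integer $j_*$ so that $\ell_1=\lambda_0L^{-j_*}$ lies in $[C_3\ell_0,LC_3\ell_0)$. Apply Lemma~\ref{lem:seed} to $u=U(T_*,x_*+\ell_1\cdot)$. Let $\Omega$ be the interval of sites whose cells meet $x_*+[-L^m\ell_1,L^m\ell_1]$. Its size is bounded independently of $M$.

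Round down the cumulative sums over $\Omega$ of the cell averages of $N\hat u((\cdot-x_*)/\ell_1)$. This defines a configuration $\hat\eta$ which equals $\eta(T_*)$ outside $\Omega$ and has the same particle numbers in $\Omega$. Let $\hat U$ be its field. For $\lambda=L^j\ell_1$,
\[
 d\big(\hat U(x_*+\lambda\,\cdot),\hat u(L^j\cdot)\big)\le C/\lambda+C\ell_1/M\le\kappa'/4 .
\]
The first term comes from the rounding and the second from the periodic copies of $\Omega$.

Realise the process by independent marked Poisson clocks of rate $CN$ on the bonds. Since $c'_{e_i}>0$, jumps of single particles inside $\Omega$ connect any two configurations on $\Omega$ with the same particle numbers. So there is an event, depending only on the clocks of the bonds meeting $\Omega$ during $[T_*,T_*+1]$, on which the two boundary clocks do not ring and $\eta(T)=\hat\eta$ in $\Omega$ at time $T=T_*+1$. Up to translation there are only finitely many cases. Hence this event has probability at least some $p'>0$ which is \emph{independent of $M$}.

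Conditionally on this event, each of the other clocks rings $CN$ times on average. So the mean of $d(U(T,x_*+\lambda\,\cdot),\hat U(x_*+\lambda\,\cdot))$ is at most $C/\lambda$. Put $u^{(j)}=U\circ(T,x_*,L^j\ell_1)$. By Markov's inequality and a sum over $j$, with conditional probability at least $1-C/\ell_0\ge\frac12$,
\begin{equation}\label{eq:start}
 d(u^{(0)}(0),\ub^\sigma_\mu(s))\le\kappa',\qquad d(u^{(j)}(0),\cC)\le\kappa\quad\text{for }0\le j\le j_* .
\end{equation}

\emph{Ascent.} Condition on the past at $T$, and assume \eqref{eq:start}. By Proposition~\ref{prop:local}, with probability at least $1-2/\ell_0\ge\frac12$, all the $u^{(j)}$ are $\delta'$-solutions on $[0,2L^2]$. Lemma~\ref{lem:up}(ii) then gives $\mathsf d_\sigma(u^{(0)})\le\beta$. By Lemma~\ref{lem:up}(i) and induction, $\mathsf d_\sigma(u^{(j_*)})\le\beta$.

The last frame is $(T,x_*,\lambda_0)$. Apply \eqref{eq:read} to $u^{(j_*)}$ with $t=(M^2t_1-T)/\lambda_0^2$ and $x'=x_*/\lambda_0$. This is allowed for large $M$, because \eqref{eq:centre} gives $|t-\frac32|+|x'|\le4C_1\delta+o(1)$. We conclude that
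\[
 \PP\Big(\Big|\int_\T u^M_n(t_1)\,\varphi\dd x-3\sigma\Big|\le1\Big)\ge\frac{p'}8\qquad\text{for }\sigma=0\text{ and for }\sigma=1 .
\]
This proves Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We have $u^M(0)\to v^0$ in probability. By the theorem, the variance of $H_M=\int_\T u_n^M(t_1)\varphi$ is therefore bounded below. As $H_M$ is bounded, this gives (i).

The conserved mass $\int_\T u_n^M$ tends in probability to $\bar m=\int_\T v^0_n>0$. Conditioning on the configuration shows that the covariance in (ii) equals $\bar m^{-2}\operatorname{Var}H_M+o(1)$.

For (iii), let $N\to\infty$, with $M\ge N^2$ so large that the theorem applies and $1/M<p_N$. Take deterministic initial configurations converging to $v^0$. By Proposition~\ref{prop:local}, each of the two events of the theorem contains a trajectory for which $u^M$ is an $o(1)$-solution on $[0,t_1]$. By (a) we obtain two periodic weak solutions with datum $v^0$ which differ at time $t_1$. By (b), there can be no smooth solution on $[0,t_1]$.
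\end{proof}

\begin{thebibliography}{99}

\bibitem{BGZ} X.~Bai, H.~Guo, M.~Zhou, Global classical solutions and uniform boundedness for the two-species SKT system, arXiv:2612.32914.

\bibitem{BMEG} D.~Bandak, A.~A.~Mailybaev, G.~L.~Eyink, N.~Goldenfeld, Spontaneous stochasticity amplifies even thermal noise to the largest scales of turbulence in a few eddy turnover times, Phys. Rev. Lett. 132 (2024); arXiv:2401.13881.

\bibitem{BS} K.~Bannai, M.~Sasada, Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on Euclidean lattices, arXiv:2111.08934.

\bibitem{BMM} V.~Bansaye, A.~Moussa, F.~Mu\~noz-Hern\'andez, Stability of a cross-diffusion system and approximation by repulsive random walks: a duality approach, arXiv:2109.07146.

\bibitem{Ben} M.~Bena\"im, Dynamics of stochastic approximation algorithms, in: S\'eminaire de Probabilit\'es XXXIII, Lecture Notes in Math. 1709, Springer, 1999.

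\bibitem{CJSY} J.~A.~Carrillo, A.~J\"ungel, J.~Skrzeczkowski, Y.~Yao, Non-uniqueness of weak solutions to cross-diffusion systems with advection, arXiv:2606.25783.

\bibitem{CDHJ} L.~Chen, E.~S.~Daus, A.~Holzinger, A.~J\"ungel, Rigorous derivation of population cross-diffusion systems from moderately interacting particle systems, J. Nonlinear Sci. 31 (2021).

\bibitem{CDJ} X.~Chen, E.~S.~Daus, A.~J\"ungel, Global existence analysis of cross-diffusion population systems for multiple species, Arch. Ration. Mech. Anal. 227 (2018).

\bibitem{DDD} E.~S.~Daus, L.~Desvillettes, H.~Dietert, About the entropic structure of detailed balanced multi-species cross-diffusion equations, J. Differential Equations 266 (2019).

\bibitem{DMR} T.~D.~Drivas, A.~A.~Mailybaev, A.~Raibekas, Statistical determinism in non-Lipschitz dynamical systems, arXiv:2004.03075.

\bibitem{EP} C.~Elbar, G.~Parker, Interfaces and non-uniqueness in a cross-diffusion system with independent drifts, arXiv:2606.25781.

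\bibitem{Fri} J.~Fritz, On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan, Comm. Math. Phys. 133 (1990).

\bibitem{GGM} P.~Germain, T.-E.~Ghoul, H.~Miura, On uniqueness for the harmonic map heat flow in supercritical dimensions, Comm. Pure Appl. Math. 70 (2017).

\bibitem{GPV} M.~Z.~Guo, G.~C.~Papanicolaou, S.~R.~S.~Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, Comm. Math. Phys. 118 (1988).

\bibitem{Kac} M.~Kac, Foundations of kinetic theory, in: Proc. Third Berkeley Symposium, vol.~III, 1956.

\bibitem{KL} C.~Kipnis, C.~Landim, Scaling Limits of Interacting Particle Systems, Springer, 1999.

\bibitem{Moo1} C.~Mooney, Finite time blowup for parabolic systems in two dimensions, Arch. Ration. Mech. Anal. 223 (2017).

\bibitem{Moo2} C.~Mooney, Singularities of complex-valued solutions to linear parabolic equations, arXiv:1805.02419.

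\bibitem{MW} T.~S.~Motzkin, W.~Wasow, On the approximation of linear elliptic differential equations by difference equations with positive coefficients, J. Math. Physics 31 (1953).

\bibitem{Qua} J.~Quastel, Diffusion of color in the simple exclusion process, Comm. Pure Appl. Math. 45 (1992).

\bibitem{SKT} N.~Shigesada, K.~Kawasaki, E.~Teramoto, Spatial segregation of interacting species, J. Theoret. Biol. 79 (1979).

\bibitem{SJ} J.~Star\'a, O.~John, Some (new) counterexamples of parabolic systems, Comment. Math. Univ. Carolin. 36 (1995).

\bibitem{Var} S.~R.~S.~Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in: Asymptotic Problems in Probability Theory, Pitman Res. Notes Math. 283, 1993.

\bibitem{Yau} H.-T.~Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, Lett. Math. Phys. 22 (1991).

\end{thebibliography}

\end{document}
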